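\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{define}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}

\begin{document}

\begin{center}
{\LARGE\bf Right-angled hyperbolic polyhedra\\[4pt]
of finite volume have dimension at most eight.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\begin{define}
A convex polyhedron in $\HH^n$ is {\bf right-angled} if each of its
dihedral angles equals $\pi/2$. A polyhedron of finite volume is
{\bf ideal} if all its vertices lie at infinity.
\end{define}

\begin{define}
An {\bf orthogonal covering} of $\E^m$ is a locally finite covering by
closed balls, any two of which either are bounded by orthogonal spheres or
have disjoint interiors. It is {\bf periodic} if it is invariant under a
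lattice of translations of rank $m$.
\end{define}

Compact right-angled polyhedra exist only for $n\le4$, see~\cite{V},
\cite{PV}. Potyagailo and Vinberg~\cite{PV} described right-angled polyhedra
of finite volume for all $n\le8$ (see also~\cite{ALR}) and proved that there
are none for $n>14$. Dufour~\cite{D} replaced $14$ by $12$.
Kolpakov~\cite{K} proved that ideal right-angled polyhedra do not exist for
$n>6$; examples are known for $n\le4$. These bounds rest on the inequalities
of Nikulin~\cite{N} and Khovanskii~\cite{Kh} for average numbers of faces.
For recent work on general Coxeter polyhedra see~\cite{GZ} and~\cite{K2}.
To our knowledge, the dimensions $9,\dots,12$, and the dimensions $5,6$ in
the ideal case, have remained open.

We close both gaps. A right-angled polyhedron of finite volume exists in
$\HH^n$ if and only if $n\le8$ (Theorem~\ref{main}), and an ideal one exists
if and only if $n\le4$ (Theorem~\ref{ideal}). The first bound is governed by
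the lattice $E_8$, which gives the only periodic orthogonal covering of
$\E^8$ (Theorem~\ref{e8}). We also deduce that for $n\ge9$ no lattice in
$\mathrm{Isom}\,\HH^n$ is isomorphic to a right-angled Coxeter group
(Theorem~\ref{lattice}).

Our setup resembles that of Felikson~\cite[Section 3.2]{F}. She studies
a Coxeter decomposition by collecting the tiles that share an ideal vertex,
reading the facets opposite to that vertex as a decomposition of a
horosphere, and counting in the Euclidean picture. We do this for the
decomposition of $\HH^n$ into copies of a right-angled polyhedron, and what
we count is the Euclidean plane angles. Arguments of a related kind exclude
acute triangulations in high dimensions~\cite{Kr}, \cite{KPP}. The main
ingredients here are two sharp estimates for these angles
(Lemmas~\ref{angle-ideal} and~\ref{angle-finite}).

\subsection*{Basic definitions}

Polyhedra have finitely many facets, and the dimensions $m$, $n$ are at least
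$2$. We use the following known facts.

\begin{itemize}
\item[(A)] The unit outward normals of two distinct facets of a right-angled
polyhedron have Lorentzian product $0$ or at most $-1$. If the volume is
finite, then each face of dimension at least $2$ is right-angled and of finite
volume, and a small horosphere centered at an ideal vertex meets the
polyhedron in a rectangular box (\cite{A}, \cite{V}, \cite{PV}).
\item[(B)] A right-angled polyhedron in $\HH^n$, $n\ge5$, is not compact
(\cite{V}, \cite{PV}).
\item[(C)] For every $n\le8$ there is a non-compact right-angled polyhedron
of finite volume in $\HH^n$ (\cite{PV}).
\end{itemize}

Let $\B$ be a periodic orthogonal covering of $\E^m$. Write $c_D$ and $r_D$
for the center and the radius of a ball $D$, and put
$$\mu(x)=\max_{D\in\B}\,\bigl(r_D^2-|x-c_D|^2\bigr).$$
Then $\mu\ge0$, and the maximum is attained only by balls containing $x$.
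The function $\mu(x)+|x|^2$ is convex and piecewise linear. Its domains of
linearity form a periodic face-to-face decomposition $\Theta$ of $\E^m$ into
compact convex polyhedra, the {\bf power diagram} of $\B$ (see~\cite{Au}).

\begin{define}
A vertex $x$ of $\Theta$ is {\bf finite} if $\mu(x)>0$ and {\bf ideal} if
$\mu(x)=0$. A $2$-face of $\Theta$ has {\bf type} $(k,l)$ if it has $k$ finite
and $l$ ideal vertices. The {\bf plane angles} at $x$ are the Euclidean angles
at $x$ of the $2$-faces containing~$x$.
\end{define}

\noindent
{\bf Notation.}

\noindent
$\HH^{m+1}$ is the upper half-space $\{(x,t): x\in\E^m,\ t>0\}$;\\
$P$ is a right-angled polyhedron of finite volume;\\
$\B(x)$ is the set of balls attaining the maximum in the definition of
$\mu(x)$;\\
$\theta(p,q)$, for $p,q>0$ and $p+q<1$, is the acute angle given by
$$\sin\theta(p,q)=\sqrt{\frac{pq}{(1-p)(1-q)}},\qquad\text{that is,}\qquad
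\tan\theta(p,q)=\sqrt{\frac{pq}{1-p-q}}\,.$$

\section{Properties of the decomposition\\ at an ideal vertex}

\subsection{Tiles containing an ideal vertex}

Let $P\subset\HH^{m+1}$ have an ideal vertex, and place it at $\infty$.
By~(A), the facets through $\infty$ stand vertically over the facets of a box
$\Pi=[0,L_1]\times\dots\times[0,L_m]$. The other facets lie on hemispheres.
We call the corresponding balls in $\E^m$ the {\bf balls of $P$}. So $P$
consists of the points over $\Pi$ lying on or outside all these hemispheres.

Let $G$ be the group generated by the reflections in the facets of $\Pi$.
Its mirrors are the hyperplanes $x_i\in L_i\mathbb Z$. In the decomposition of
$\HH^{m+1}$ generated by reflections of $P$, the tiles containing $\infty$ are
the polyhedra $gP$, $g\in G$. Denote by $\B_P$ the set of all $G$-images of the
balls of $P$.

\begin{lemma}\label{cover}
{\rm (1)} A mirror of $G$ meeting the interior of a ball of $\B_P$ contains the
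center of that ball.

{\rm (2)} A ball of $\B_P$ whose interior meets $\Pi$ is a ball of $P$.

{\rm (3)} $\B_P$ is a periodic orthogonal covering.
\end{lemma}

\begin{proof}
Take a ball of $P$ with center $c$ and radius $r$. Let $d$ be the signed
distance from $c$ to the hyperplane of a facet of $\Pi$, positive on the side
of $\Pi$. The product of the two outward normals is $-d/r$. By~(A), either
$d=0$ or $d\ge r$. Hence $c\in\Pi$, and the projection of the open ball to the
$i$-th axis lies in $(0,L_i)$, or is centered at $0$ and lies in
$(-L_i,L_i)$, or is centered at $L_i$ and lies in $(0,2L_i)$. This gives~(1)
for the balls of $P$, and so for their images.

If the interior of $D\in\B_P$ meets $\Pi$, then $c_D\in\Pi$ by~(1). Each
$G$-orbit meets $\Pi$ exactly once. So $D$ has the same center and radius as
the ball of $P$ of which it is an image. This gives~(2).

Suppose that two distinct balls of $\B_P$ have a common interior point.
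Applying an element of $G$, we may assume that the point is in $\Pi$. Then
both are balls of $P$. The product of their normals equals
$$\frac{r^2+r'^2-|c-c'|^2}{2rr'}>-1,$$
so it vanishes by~(A), and the spheres are orthogonal. The balls of $P$ cover
$\Pi$, since otherwise $P$ would contain the whole column over an open subset
of $\Pi$ and would have infinite volume. Finally, $\B_P$ consists of finitely
many orbits of the crystallographic group $G$, so it is locally finite and
periodic.
\end{proof}

\subsection{Two types of vertices}

Let $\B$ be any periodic orthogonal covering. For a fixed $x$ and small $y$ we
have
\begin{equation}\label{local}
\mu(x+y)=\mu(x)-|y|^2+2\max_{D\in\B(x)}(c_D-x,\,y).
\end{equation}
Thus near $x$ the decomposition $\Theta$ is the fan of domains of linearity of
the last term. In particular, the face having $x$ in its relative interior is
parallel to the orthogonal complement of the affine hull of the points $c_D$,
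$D\in\B(x)$, and has the same dimension as this complement.

\begin{lemma}\label{finite}
Let $\mu(x)>0$. Then the balls of $\B(x)$ are pairwise orthogonal, and the face
having $x$ in its relative interior has codimension $|\B(x)|-1$.

If $x$ is a vertex and $r_1,\dots,r_{m+1}$ are the radii of these balls, then
the numbers $p_i=\mu(x)/r_i^2$ have sum $1$, and the plane angles at $x$ are
$$\pi/2+\theta(p_i,p_j),\qquad 1\le i<j\le m+1.$$
\end{lemma}

\begin{proof}
The balls contain $x$ in their interiors, so they are pairwise orthogonal.
Let $c_i$ be their centers, and put $y_i=x-c_i$, $h=\sqrt{\mu(x)}$. We have
$|y_i|^2=r_i^2-h^2$ and $|y_i-y_j|^2=r_i^2+r_j^2$, whence
$$(y_i,y_j)=-h^2\qquad(i\ne j).$$
So the vectors $(y_i,h)/r_i\in\E^{m+1}$ are orthonormal. Therefore the centers
are affinely independent, which proves the first statement.

At a vertex these vectors form a basis, so the squares $p_i$ of their last
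coordinates have sum $1$. By~(\ref{local}), the fan at $x$ is the normal fan
of the simplex with vertices $c_i$. It has $m+1$ rays, and any two of them span
a $2$-face. The rays are directed along the vectors $y_j$, because
$(c_i-x,y_j)$ equals $h^2$ for $i\ne j$ and is negative for $i=j$. The cosine of
the angle between $y_i$ and $y_j$ is
$$-\frac{h^2}{\sqrt{(r_i^2-h^2)(r_j^2-h^2)}}=-\sin\theta(p_i,p_j).$$
\end{proof}

\begin{lemma}\label{cusp}
Let $\mu(x)=0$. Then $x$ is a vertex of $\Theta$, and $\B(x)$ consists of $2m$
balls. Their radii can be denoted by $r_i^\pm$ so that, in suitable orthonormal
coordinates with origin $x$, the fan at $x$ consists of the cones over the
faces of the box
$$[-1/r_1^-,\,1/r_1^+]\times\dots\times[-1/r_m^-,\,1/r_m^+].$$
\end{lemma}

\begin{proof}
The point $x$ is on the boundary of every ball of $\B(x)$. So any two of the
vectors $c_D-x$ are orthogonal or oppositely directed. Choose coordinates in
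which they lie on the coordinate semi-axes, at most one on each. If the
semi-axis with direction $y$ contained none of them, then~(\ref{local}) would
give $\mu(x+\varepsilon y)<0$ for small $\varepsilon>0$. Hence all $2m$
semi-axes are occupied. The inequality $\max_D(c_D-x,y)\le1$ now defines the
box in the statement.
\end{proof}

\subsection{Two-dimensional faces}

\begin{lemma}[Area property]\label{area}
A $2$-face of type $(k,l)$ satisfies $k+2l\ge5$.
\end{lemma}

\begin{proof}
By Lemma~\ref{cusp}, $\mu$ is positive on the face away from its ideal
vertices. Lift the face to $\HH^{m+1}$ by the map $x\mapsto(x,\sqrt{\mu(x)})$.
By Lemma~\ref{finite}, the image lies in the intersection of $m-1$ pairwise
orthogonal hemispheres, which is a hyperbolic plane. It is a convex polygon,
cut from this plane by the exteriors of the other hemispheres. A finite vertex
lifts to a point where $m+1$ pairwise orthogonal hemispheres meet, so the
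hyperbolic angle there is $\pi/2$. An ideal vertex lifts to a point at
infinity. The area of the polygon is therefore
$$(k+l-2)\pi-k\pi/2=(k+2l-4)\pi/2,$$
and it is positive.
\end{proof}

\begin{lemma}\label{symmetric}
Let $\B=\B_P$. Then $\Theta$ has a $2$-face of type $(k,l)$ with $k$ even.
If $P$ is ideal, then $\Theta$ has no finite vertices and has a $2$-face of type
$(0,l)$ with $l$ even.
\end{lemma}

\begin{proof}
Fix a mirror $M$ of $G$. If $x\in M$ and $\mu(x)>0$, then by
Lemma~\ref{cover}(1) all balls of $\B(x)$ are centered on $M$. So the face having
$x$ in its relative interior contains a segment through $x$ perpendicular to $M$.
In particular, no finite vertex lies on $M$.

The faces of $\Theta$ cut $M$ into compact polyhedra. Take an edge $e$ of this
decomposition and an interior point $x$ of $e$. Then $x$ is not a vertex of
$\Theta$, so $\mu(x)>0$. Let $Q$ be the face of $\Theta$ having $x$ in its
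relative interior. It is transversal to $M$ and $Q\cap M=e$, so $\dim Q=2$.
The reflection in $M$ preserves $\Theta$ and fixes $x$. Hence it preserves $Q$
and splits the finite vertices of $Q$ into pairs.

Now let $P$ be ideal. We claim that at a point $z$ with $\mu(z)>0$ the number
of balls in $\B(z)$ plus the number of mirrors through $z$ is at most $m$.
We may assume that $z\in\Pi$. By Lemma~\ref{cover}(2), these balls and mirrors
correspond to facets of $P$ passing through the point
$(z,\sqrt{\mu(z)})\in P$. They are pairwise orthogonal by~(A). If there were
$m+1$ of them, this point would be a vertex of $P$ inside $\HH^{m+1}$.

By the claim and Lemma~\ref{finite}, $\Theta$ has no finite vertices, and $M$
contains no interior point of an edge of $\Theta$. So both ends of $e$ are
vertices of $Q$. The reflection splits the remaining vertices of $Q$ into pairs.
\end{proof}

\subsection{Plane angles}

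\begin{lemma}\label{angle-ideal}
For $m\ge3$ the mean of the plane angles at an ideal vertex $x$ is at most
$2\arcsin(1/\sqrt m)$. In the case of equality, all balls of $\B(x)$ have the
same radius.
\end{lemma}

\begin{proof}
We first show that positive numbers $q_1,\dots,q_m$ with sum $1$ satisfy
\begin{equation}\label{arcsin}
\sum_i\arcsin\sqrt{q_i}\le m\arcsin(1/\sqrt m),
\end{equation}
with equality only if they are all equal. Fix a small $\varepsilon>0$ and
maximize the left side on the compact set $\sum q_i=1$, $q_i\ge\varepsilon$.
The derivative of $\arcsin\sqrt q$ is $1/(2\sqrt{q(1-q)})$. If $a>b$ are two of
the coordinates, then $a+b<1$, so $a(1-a)>b(1-b)$. Thus a small transfer from
$a$ to $b$ increases the sum. So all coordinates of a maximum point are equal,
and~(\ref{arcsin}) follows.

The plane angles at $x$ are the angles at which the $m2^{m-1}$ edges of the box
of Lemma~\ref{cusp} are seen from the origin. Cut each edge parallel to the
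$i$-th axis by the $i$-th coordinate hyperplane. The part ending at a vertex
$u=(u_1,\dots,u_m)$ of the box is seen at the angle $\arcsin(|u_i|/|u|)$.
Apply~(\ref{arcsin}) with $q_i=u_i^2/|u|^2$ at each of the $2^m$ vertices.
The sum of all plane angles is at most $m2^m\arcsin(1/\sqrt m)$.
Equality means that $|u_1|=\dots=|u_m|$ at every vertex, that is, all the
radii $r_i^\pm$ coincide.
\end{proof}

\begin{lemma}\label{angle-finite}
For $m=8$ the mean of the plane angles at a finite vertex $x$ is at most
$\pi/2+\arcsin(1/8)$. In the case of equality, all balls of $\B(x)$ have the
same radius.
\end{lemma}

\begin{proof}
Note that $\theta(1/9,1/9)=\arcsin(1/8)$. By Lemma~\ref{finite}, it suffices
to prove that for every small $\varepsilon>0$ the only maximum point of
$$f=\sum_{1\le i<j\le9}\theta(p_i,p_j)$$
on the compact set $\sum p_i=1$, $p_i\ge\varepsilon$ is $(1/9,\dots,1/9)$.
We shall use the formula
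\begin{equation}\label{derivative}
\frac{\partial\theta}{\partial p}(p,q)=\frac{\tan\theta(p,q)}{2p(1-p)}
=\frac{\sqrt q}{2\sqrt{p(1-p)^2(1-p-q)}}\,.
\end{equation}
Take a maximum point, and let $b$ be its smallest coordinate.

\smallskip
{\it Step 1. No coordinate $a$ satisfies $b<a\le1/2$.}

Suppose that there is such a coordinate. We claim that
\begin{equation}\label{cubic}
(1-b)^2(a+6b)\le7a(1-a)^2.
\end{equation}
The left side has derivative $(1-b)(6-2a-18b)$ in $b$, so it increases on
$0\le b\le1/9$. If $a\le1/9$, we obtain~(\ref{cubic}) by replacing $b$ with $a$.
Let $1/9\le a\le1/2$. Since $b\le(1-a)/8$, the left side is at most
$(7+a)^2(3+a)/256$. This function of $a$ is convex on $[1/9,1/2]$, while
$7a(1-a)^2$ is concave there. At $a=1/9$ both equal $448/729$, and at $a=1/2$
their values are $1575/2048<7/8$. This proves~(\ref{cubic}).

Now decrease $a$ and increase $b$ with unit speed. Since $b(1-b)<a(1-a)$,
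the term $\theta(a,b)$ has positive derivative by~(\ref{derivative}). Let $q$ be
any of the seven other coordinates, and put $R=1-a-q$. Then $R$ is a sum of
seven coordinates, so $R\ge7b$, and
$$1-b-q=R+a-b\le R\,\frac{a+6b}{7b}\,.$$
Together with~(\ref{cubic}) this gives
$$b(1-b)^2(1-b-q)\le a(1-a)^2(1-a-q).$$
By~(\ref{derivative}), the sum $\theta(a,q)+\theta(b,q)$ has non-negative
derivative. So $f$ increases, which is impossible at a maximum point.

\smallskip
{\it Step 2. No coordinate exceeds $1/2$.}

Otherwise, by Step~1, eight coordinates equal $b<1/16$ and the ninth equals
$1-8b$. Using $\theta<\tan\theta$ and $\sqrt{1-8b}\le1-4b$, we get
$$f<8\sqrt{\frac{1-8b}{7}}+\frac{28b}{\sqrt{1-2b}}
\le\frac8{\sqrt7}(1-4b)+30b<3.03+18b<4.2.$$
But $f(1/9,\dots,1/9)=36\arcsin(1/8)>4.5$.

\smallskip
Hence all coordinates are equal to $b$.
\end{proof}

\begin{lemma}[Angle property]\label{sum}
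Suppose that the mean plane angle is at most $\alpha$ at each finite vertex and
at most $\beta$ at each ideal vertex. For a $2$-face $Q$ of type $(k,l)$ put
$$\delta(Q)=(k+l-2)\pi-k\alpha-l\beta.$$
Suppose that $\delta(Q)\ge0$ for all $Q$. Then $\delta(Q)=0$ for all $Q$, and
the bound on the mean angle is attained at every vertex.
\end{lemma}

\begin{proof}
The lattice of periods acts freely on the vertices and on the $2$-faces, with
finitely many orbits. Add up the plane angles over the orbits of pairs
$(x,Q)$, where $x$ is a vertex of $Q$. Grouping by faces, we get
$\sum_Q(k+l-2)\pi$, since each $Q$ is a Euclidean polygon. Grouping by
vertices, we get at most $\sum_Q(k\alpha+l\beta)$, with equality only if the
bound is attained at every vertex. Thus $\sum_Q\delta(Q)\le0$, and the lemma
follows.
\end{proof}

\section{Classification of the dimensions}

\subsection{There is no right-angled polyhedron of finite volume in $\HH^9$}

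\begin{lemma}\label{eight}
For a periodic orthogonal covering of $\E^8$, every $2$-face of $\Theta$ has type
$(1,2)$, and all balls have the same radius.
\end{lemma}

\begin{proof}
By Lemmas~\ref{angle-ideal} and~\ref{angle-finite}, in Lemma~\ref{sum} we may take
$$\alpha=\arccos(-1/8),\qquad \beta=2\arcsin(1/\sqrt8)=\arccos(3/4).$$
Since $\cos2\beta=1/8$, we have $\alpha+2\beta=\pi$. Therefore
$$\delta(Q)=2\beta k+(\pi-\beta)l-2\pi.$$
This expression strictly increases in $k$ and in $l$. The minimal pairs
allowed by the Area property are $(5,0)$, $(3,1)$, $(1,2)$ and $(0,3)$.
The values of $\delta$ for them are collected in Table~1. Since
$\pi/5<\beta<\pi/3$, these values are positive, except for the value $0$ at
$(1,2)$. By the Angle property, every $2$-face has type $(1,2)$, and at each
vertex $x$ the balls of $\B(x)$ have equal radii.

Every ball $D$ has an $8$-dimensional cell in $\Theta$, since $c_D$ lies in no
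other ball. Adjacent cells have a common vertex. So all radii are equal.
\end{proof}

Suppose that $P\subset\HH^9$ is right-angled and of finite volume. By~(B) it has
an ideal vertex, so Lemma~\ref{cover} gives a periodic orthogonal covering
$\B_P$ of $\E^8$. By Lemma~\ref{eight}, every $2$-face of its power diagram has
exactly one finite vertex. This contradicts Lemma~\ref{symmetric}.

By~(A), an example in a higher dimension would have a $9$-dimensional face of the
same kind. Together with~(C), this yields our main result.

\begin{theorem}\label{main}
A right-angled polyhedron of finite volume exists in $\HH^n$ if and only if
$n\le8$.
\end{theorem}

\subsection{There is no ideal right-angled polyhedron in $\HH^5$}

Suppose that $P\subset\HH^5$ is ideal and right-angled, and consider the
covering $\B_P$ of $\E^4$. By Lemma~\ref{symmetric}, all vertices of $\Theta$ are
ideal. By Lemma~\ref{angle-ideal}, we may take $\beta=\pi/3$ in Lemma~\ref{sum};
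the value of $\alpha$ plays no role. A $2$-face with $l$ vertices has
$$\delta(Q)=(l-2)\pi-l\pi/3=2\pi(l-3)/3\ge0.$$
By the Angle property, every $2$-face is a triangle. But by
Lemma~\ref{symmetric} some $2$-face has an even number of vertices, a
contradiction.

Faces of an ideal polyhedron are ideal, so higher dimensions are excluded as
well. For $n=2,3,4$ the ideal triangle, the regular ideal octahedron and the
regular ideal $24$-cell are examples. We arrive at the second result.

\begin{theorem}\label{ideal}
An ideal right-angled polyhedron exists in $\HH^n$ if and only if $n\le4$.
\end{theorem}

\subsection{There is a unique periodic orthogonal covering of $\E^8$}

The lattice $E_8$ is even and has covering radius $1$ (see~\cite[Chapter 4]{CS}).
Hence the unit balls centered at its points form a periodic orthogonal covering.
In particular, the estimates used in Lemma~\ref{eight} cannot be improved.

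\begin{theorem}\label{e8}
A periodic orthogonal covering of $\E^m$ exists if and only if $m\le8$.
For $m=8$ it is similar to the covering given by $E_8$.
\end{theorem}

\begin{proof}
For $m\le7$ coverings are provided by~(C) and Lemma~\ref{cover}.

Let $m\ge9$. The cell of a ball $D$ is a compact polyhedron contained in $D$.
Vertical projection identifies the hemisphere over $D$ with the Klein model of
$\HH^m$ in $D$. So the cell lifts to a polyhedron of finite volume in $\HH^m$.
This polyhedron is right-angled by Lemma~\ref{finite}, which contradicts
Theorem~\ref{main}.

Let $m=8$. By Lemma~\ref{eight}, we may assume that all radii equal $1$.
Then $\Theta$ is the Voronoi decomposition of the set of centers. Consider the
dual Delaunay decomposition. By Lemmas~\ref{finite} and~\ref{cusp}, its cells are
regular simplices and regular cross-polytopes with edge $\sqrt2$.
By Lemma~\ref{eight}, each face of codimension $2$ lies in exactly one simplex
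and two cross-polytopes.

It follows that all neighbors of a simplex are cross-polytopes, and that the
neighbors of a cross-polytope across two adjacent facets are of different kinds.
So once one neighbor of a cross-polytope is known, the kinds of all its neighbors
are known. A regular cell of a given kind is determined by one of its facets and
the side on which it lies. Hence the whole decomposition is determined by any
one of its simplices. The same applies to the covering given by $E_8$, so the two
coverings are congruent.
\end{proof}

\subsection{Right-angled Coxeter groups as lattices}

The next lemma is a version for non-uniform lattices of a familiar fact about
cocompact actions of Coxeter groups (compare~\cite{CD}). We include a proof that
covers both cases.

\begin{lemma}\label{reflections}
Let $\Gamma\subset\mathrm{Isom}\,\HH^n$, $n\ge3$, be a lattice, and let
$(\Gamma,S)$ be an abstract Coxeter system. Then every $s\in S$ is a reflection in
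a hyperplane.
\end{lemma}

\begin{proof}
The set $S$ is finite, because $\Gamma$ is finitely generated. Suppose that the
fixed subspace $X$ of the involution $s$ has codimension at least $2$.
For $R>0$ let $U_R$ be the set of points at distance at least $R$ from $X$.
It is path connected.

The intersection of $U_R$ with any horosphere is path connected too. Indeed, take
the horosphere to be $t=\mathrm{const}$. If $X$ is a point or a vertical subspace,
then the distance to $X$ along the horosphere is an increasing function of the
Euclidean distance to an affine subspace of codimension at least $2$.
Otherwise, write $x=(u,w)$ so that $X$ is given by $w=0$, $|u|^2+t^2=\rho^2$.
Here $w$ has at least one coordinate, and the distance $d$ to $X$ satisfies
$$t^2\sinh^2d=|w|^2+\frac{(|u|^2+|w|^2+t^2-\rho^2)^2}{4\rho^2}\,.$$
The right side increases with $|w|$ and tends to infinity as $|x|\to\infty$.
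So every point of the intersection can be joined within it to the exterior of a
large ball, which is connected and lies in the intersection.

Remove from $\HH^n$ an invariant locally finite family of open horoballs with
disjoint closures, so that $\Gamma$ acts cocompactly on the remainder $Y$.
Fix $o\in Y$. The limit set of $\Gamma$ is the whole sphere, so there is
$g\in\Gamma$ with $go\in U_R$. Join $go$ to $sgo$ in $U_R$, and replace the parts
of the path inside the horoballs by paths on the horospheres. We obtain a path in
$U_R\cap Y$.

Since the action on $Y$ is proper and cocompact, this path is followed by a path
from $g$ to $sg$ in the Cayley graph of $(\Gamma,S)$. More precisely, there is such
a path whose vertices $\gamma$ all satisfy $d(\gamma o,X)\ge R-C$, where $C$ does
not depend on $R$. The wall of $s$ in the Cayley graph separates $g$ from $sg$.
So the path has an edge $\{\gamma,\gamma s'\}$ with $s'\in S$ and
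$s\gamma=\gamma s'$. The midpoint of $\gamma o$ and $s\gamma o$ lies in $X$, whence
$d(\gamma o,X)\le d(o,s'o)/2$. For large $R$ this is impossible.
\end{proof}

\begin{theorem}\label{lattice}
The group $\mathrm{Isom}\,\HH^n$ contains a lattice isomorphic to a right-angled
Coxeter group if and only if $n\le8$.
\end{theorem}

\begin{proof}
For $n\le8$ take the reflection group of a polyhedron from~(C). Let $n\ge9$, and
let $\Gamma$ be such a lattice. By Lemma~\ref{reflections}, it is generated by
finitely many reflections, so it has a fundamental Coxeter polyhedron of finite
volume. A dihedral angle $\pi/j$ of this polyhedron gives an element of order $j$.
Elements of finite order in a right-angled Coxeter group have order at most $2$.
Hence the polyhedron is right-angled, contrary to Theorem~\ref{main}.
\end{proof}

\section{Tables}

\begin{center}
Table 1: Minimal types of $2$-faces for $m=8$, where $\beta=\arccos(3/4)$.

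\medskip
\begin{tabular}{|c|c|c|}
\hline
Type $(k,l)$ & $\delta$ & Approximate value\\
\hline
$(5,0)$ & $10\beta-2\pi$ & $54.1^\circ$\\
$(3,1)$ & $5\beta-\pi$ & $27.0^\circ$\\
$(1,2)$ & $0$ & $0$\\
$(0,3)$ & $\pi-3\beta$ & $55.8^\circ$\\
\hline
\end{tabular}

\bigskip
Table 2: Dimensions of right-angled polyhedra.

\medskip
\begin{tabular}{|c|c|c|c|}
\hline
Class & Earlier bound & Largest dimension & Reference\\
\hline
compact & $4$ & $4$ & \cite{V}, \cite{PV}\\
ideal & $6$ & $4$ & Theorem~\ref{ideal}\\
finite volume & $12$ & $8$ & Theorem~\ref{main}\\
\hline
\end{tabular}
\end{center}

\end{document}
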